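\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\kk}{\mathfrak k}
\newcommand{\sfs}{\mathsf s}
\newcommand{\mL}{\mathcal L}
\newcommand{\mF}{\mathcal F}
\newcommand{\mR}{\mathcal R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bz}{\mathbf z}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Harmonic maps to the two-sphere]{Existence of stationary harmonic maps from closed three-manifolds to the two-sphere}
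\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed Riemannian three-manifold admits infinitely many nonconstant stationary harmonic maps to the round two-sphere, each of finite Morse index and smooth away from finitely many points. This extends the existence theorem of Karpukhin and Stern, in dimension three, to the basic target excluded by their hypothesis on stable minimal spheres. No assumption is made on the metric or the topology of the domain. The maps are obtained by placing thin bubbles along a stationary geodesic net.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Existence of harmonic maps}
A map $u\in W^{1,2}(M,N)$ is a \emph{stationary harmonic map} if it is critical for $E(u)=\frac12\int_M|du|^2$ under variations of both the target and the domain. Existence is classical when $N$ has nonpositive curvature \cite{ES} and when $M$ is the two-sphere \cite{SU}. For general domains of higher dimension, the principal result is due to Karpukhin and Stern \cite[Theorem 1.1]{KS}. They assume that $N$ is closed, that $\pi_\ell(N)\neq0$ for some $\ell\geq3$, and that \emph{$N$ contains no stable minimal two-sphere}. They conclude that every closed $M^n$, $n\geq 3$, has a nonconstant stationary harmonic map to $N$ of index at most $\ell+1$, with singular set of dimension at most $n-3$.

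The hypothesis on stable spheres prevents min-max sequences from concentrating in codimension two, see \cite{Lin,Hsu}. It excludes every target with $\pi_2(N)\ne0$, and \cite[Remark 1.2]{KS} singles out $\mathbb S^2$ as the simplest case left open. Later work has improved the regularity statement for particular targets \cite{Li,Kr}. We settle the existence problem for $\mathbb S^2$ in dimension three.

\begin{theorem}\label{main}
Let $(M^3,g)$ be any closed Riemannian three-manifold. There is a sequence of stationary harmonic maps
$$u_j\colon (M^3,g)\to\mathbb S^2$$
to the round sphere with $E(u_j)\to\infty$. Each $u_j$ has finite Morse index and is smooth away from a finite set.
\end{theorem}

Composition with a totally geodesic isometric immersion preserves stationary harmonic maps. Every non-flat compact symmetric space contains a totally geodesic immersed round two-sphere \cite{Hel}. Hence we obtain the following.

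\begin{corollary}
Let $N$ be a compact symmetric space which is not flat, for instance $\mathbb{CP}^k$. Every closed Riemannian three-manifold admits stationary harmonic maps to $N$ of arbitrarily large energy with finite singular set.
\end{corollary}

\subsection{Maps to the two-sphere}
Brezis, Coron and Lieb \cite{BCL} showed that the energy of $\mathbb S^2$-valued maps with prescribed singularities concentrates on segments joining the singular points. Relaxed energies yield many weakly harmonic maps \cite{BBC,HLP,Riv}, and Ziener \cite{Zi} recently found a nonconstant one with constant trace. These constructions do not provide stationarity, which requires the force at each singular point to vanish. Jiang, Li and Yu \cite{JLY} built stationary maps from bubbles whose scale varies along a line and vanishes at the singular points. In their work the target is $\mathbb S^2\times\mathbb T^3$, and its metric is adjusted to fit the map. Here both metrics are fixed.

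\subsection{Ideas of the proofs}
In a stereographic coordinate our maps are close to $\rho H$, where $\rho$ is tiny. The function $H$ is harmonic off a geodesic net $\Gamma$ and has a pole $z(s)/w$ along each edge, $w$ being a complex normal coordinate. Thus each edge carries a bubble of scale $\rho|z(s)|$. The function $z$ vanishes at the vertices, which become the singular points. To leading order, stationarity asks that $\Gamma$ be stationary with multiplicity one. Harmonicity asks that
$$\log(1/\rho)\,\big(z''+\tfrac12\mathrm{Ric}(\partial_s,\partial_s)z\big)=-2\,\partial_{\bar w}(\text{field of the other edges}).$$
A logarithm of this kind also governs the bubble scale in the harmonic map flow \cite{DDW}.

We treat $\log(1/\rho)$ as an eigenvalue. Two oppositely oriented edges of length $l$ at distance $D$ produce an eigenvalue of order $l^2/D^2$. Their field then keeps the bubbles on all the other edges open. Since $\rho$ is exponentially small in $1/D$, the gluing can afford to lose any power of $D$.

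The geometric task is to find, \emph{for an arbitrary metric}, an embedded nondegenerate net containing such a pair, with $D$ small compared with the complexity of the net. Nondegenerate nets have been studied for generic metrics \cite{St,LS,Ta}. In Section \ref{sec:net} we replace genericity by discrete choices. We start from a weighted net, obtained by the duality used for tensegrities \cite{RW}, and round its weights by the Beck--Fiala method. Section \ref{sec:red} treats the equation for $z$, and Section \ref{sec:glue} contains the gluing. There we first solve modulo auxiliary forces and then remove them by varying parameters, a strategy familiar from the work of Kapouleas \cite{Kap}.

\subsection{Discussion}
One would like to delete the hypothesis on stable spheres from \cite[Theorem 1.1]{KS} for all $n\geq 3$ and all targets. We do not achieve this. The construction of nets is special to $n=3$, and the last step of the proof uses the isometries of $\mathbb S^2$. We also give no uniform bound for the index, and our maps do have singular points.

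\section{Construction of the geodesic nets}\label{sec:net}

We assume that $M$ is connected and write $\kk$ for its algebra of Killing fields. We put $\Delta=\operatorname{div}\nabla$ and let $G\sim1/(4\pi d)$ be the Green function.

Fix a small $L_0=L_0(M,g)>0$. A \emph{vertex} is a point together with an orientation of its tangent space. An \emph{edge} is a geodesic of length $L<L_0$ between two vertices whose orientations disagree after parallel transport. Along an edge $e$ we use Fermi coordinates $(s,w)\in\mathbb R\times\mathbb C$ which are positively oriented at $s=0$. Then $(L-s,w)$ is positively oriented at the other end. Set
$$\sfs=s(L-s)/L,\qquad P_e=\partial_s^2+\tfrac12\mathrm{Ric}(\partial_s,\partial_s).$$
The Dirichlet inverse $P_e^{-1}$ has a negative kernel, comparable in size to $\min(s,t)(L-\max(s,t))/L$.

The total length $\mL$ of a graph is a function of the positions of its vertices. We call $\nabla\mL$ the \emph{force}. Vector fields on the vertex set are measured in the supremum norm, while orthogonality refers to the $\ell^2$ product. The force is always orthogonal to $\kk$.

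\subsection{Good edges}
For a function $U$ defined near $e$, let $\zeta_e[U]=P_e^{-1}(\partial_{\bar w}U|_e)$. Given a unit vector $\mathbf d\in T_{x_*}M$, let $U_*=\mathbf d\cdot\nabla_yG(\cdot,y)|_{y=x_*}$. Call $e$ \emph{good} if $x_*\notin e$ and $\inf|\zeta_e[U_*]|/\sfs>0$. This is an open condition.

\begin{lemma}\label{good}
One can choose $(x_*,\mathbf d)$ so that good edges are dense.
\end{lemma}
\begin{proof}
Fix $e$ and write $\zeta=\zeta_e[U_*]$. Let $\theta_0,\theta_1>0$ solve $P_e\theta=0$ with boundary values $(1,0)$ and $(0,1)$. Then $\zeta'(0)$ and $\zeta'(L)$ are the derivatives along $\mathbf d$ of functions $\Psi_1+i\Psi_2$ and $\Psi_3+i\Psi_4$. These are harmonic off $e$, with singular parts proportional to $\theta_0/\bar w$ and $\theta_1/\bar w$. So the real functions $\Psi_i$ are linearly independent modulo constants.

Suppose that the two slopes are $\mathbb R$-dependent for an open set of $(x_*,\mathbf d)$. Then $d\Psi_1\,d\Psi_4=d\Psi_2\,d\Psi_3$ as quadratic forms on an open set. On a smaller open set, $d\Psi_1\neq0$ is parallel to $d\Psi_2$ or to $d\Psi_3$. A harmonic function of $\Psi_1$ is affine in $\Psi_1$, so unique continuation gives a contradiction. By Baire's theorem we may choose $(x_*,\mathbf d)$ so that the slopes are independent for a dense set of edges.

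Take such an edge and move its ends $a,b$ along its geodesic. We have $\partial_a\zeta(s)=-\zeta'(a)\theta_0(s)$ and $\partial_b\zeta(s)=-\zeta'(b)\theta_1(s)$. Hence the interior zeros of $(a,b,s)\mapsto\zeta(s)$ form a curve, and almost every nearby $(a,b)$ is good.
\end{proof}

By the Kuratowski--Ulam theorem there is a residual set $M_*$ of points $y$ such that good edges are dense among the edges issuing from $y$. Fix Fermi coordinates $(s,w)$ along a geodesic from $x_*$, with $\partial_{\Im w}=\mathbf d$. Let $\Omega$ be the set of unit vectors $\bu\in T_{x_*}M$ with $|\Re dw(\bu)|>\frac12$ and $|\Im dw(\bu)|>\frac12$. It is open and symmetric.

\subsection{Weighted nets}
Let $\mathcal B$ be the compact manifold of vertices $a$ marked with a unit tangent vector $t_a$. A pair $a,b\in\mathcal B$ is \emph{admissible} if it is joined by an edge, of direction $\bu$, and $|\det(t_a,t_b,\bu)|>\frac12$ after parallel transport. Write $\ell_{ab}$ for the length of this edge. The next lemma is proved in the appendix.

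\begin{lemma}\label{weighted}
There are arbitrarily dense finite sets $V\subset\mathcal B$ whose graph of admissible pairs has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $d\ell_{ab}(\xi)=0$ for all edges, then $\xi\in\kk$.
\item There are weights $p_{ab}\in(0,1)$ for which $\sum p_{ab}\ell_{ab}$ is critical at $V$, and its Hessian has kernel $\kk$.
\end{enumerate}
Both properties persist when $V$ is perturbed and the same edges are kept.
\end{lemma}

\subsection{Nets of multiplicity one}
Fix a large integer $A$. For $m\to\infty$ put
$$l=m^{-1/2},\qquad D=m^{-A}.$$

\begin{proposition}\label{net}
For infinitely many $m$ there is a graph $\Gamma$ with $O(m^2)$ edges, each of length at least $l/2$, and with total length at least $m$, such that:
\begin{enumerate}[label=\textup{(N\arabic*)}]
\item $\nabla\mL=0$, and $\|\xi\|\leq m^2\|\Hess\mL\,\xi\|$ for $\xi\perp\kk$.
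\item There is an edge $e_0$ with ends within $O(D^2)$ of $(s,w)=(0,0)$ and $(l,0)$, and an edge $e_1$ with ends within $O(D^2)$ of $(0,D)$ and $(l,D)$. Their initial vertices are oriented positively and negatively, respectively.
\item Every other edge either converges to one of finitely many good edges, or has length bounded below and leaves a vertex of $e_0\cup e_1$ in a direction converging to a vector of $\Omega$.
\item Let $x\in e$ and $x'\in e'$, where $e\neq e'$ and $\{e,e'\}\neq\{e_0,e_1\}$. If the edges share a vertex $o$, then $d(x,x')\geq m^{-2}(d(x,o)+d(x',o))$. Otherwise $d(x,x')\geq m^{-2}(\sfs(x)+\sfs(x')+D)$.
\end{enumerate}
\end{proposition}

We use the following rounding theorem \cite{BF,KLR}: \emph{if the columns of a real matrix $\mathsf M$ have $\ell^1$ norm at most $C$ and $\pi\in[0,1]^E$, there is $\epsilon\in\{0,1\}^E$ with $\|\mathsf M(\epsilon-\pi)\|_\infty\leq2C$.}

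\begin{proof}
We build graphs $B_k$, $0\leq k\leq2A$, with vertex sets $X_k\cup Y_k$, passing to subsequences freely. The set $Y_k$ has a fixed number of points. They converge to points of $M_*\cup\{x_*\}$, and no nonzero Killing field vanishes at all the limits. The set $Y_0$ consists of the four points in (N2), joined by $e_0$ and $e_1$, and of finitely many points of $M_*$. Steps 1--4 construct $B_k$ from $Y_k$, and we omit the index there.

\emph{Step 1: the limit graph.} Take $V$ from Lemma \ref{weighted}. Join each $y\in Y$ to several points of $V$, using different points for different $y$. Choose the limit directions at $y$ to span positively, and to lie in $\Omega$ if $y\to x_*$. Give these edges weights $p_{yb}\in(0,1)$ whose force at $y$ vanishes in the limit. After perturbing $V$, the limit graph is in general position, in the following sense.
\begin{itemize}
\item Edges not ending at $x_*$ are good. Distinct edges, including those chosen earlier, meet only at common ends and are not parallel there.
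\item At $a\in V$, any two edge directions form a basis with $t_a$. At $x_*$, any two form a basis with $\partial_s$, and also with $\partial_{\Re w}$.
\item At $a\in V$, the vectors $\mathbf f_{ab}$, $b\in V$, span. Here $\mathbf f_{ab}$ is the derivative of the direction of $ab$ at $a$ as $b$ moves along $t_b$.
\end{itemize}

\emph{Step 2: rounding.} Put $\lambda=m^{-1/10}$. Let $X$ consist of the points $x_{a,i}=\exp_a(\lambda i\,t_a/m)$, $1\leq i\leq m$. The \emph{candidate} edges are all $x_{a,i}x_{b,j}$ and $yx_{b,j}$ lying over edges of the limit graph.

The linear map sending weights $\pi$ on the candidates to $m^{-1}$ times their force has a right inverse on $\kk^\perp$, uniformly bounded in the supremum norms. To see this, first let $\lambda=0$. A prescribed value at $y$ is produced by the edges at $y$, with effect $O(1/m)$ on $X$. The means over $i$ of the prescribed values on $X$ are produced by weights independent of $i,j$, by Lemma \ref{weighted}(a). Expand the remainder at $x_{a,i}$ in the edge directions at $a$, with coefficients $\alpha^b_{a,i}$ of mean zero in $i$. It is produced by the weights $\alpha^b_{a,i}+\alpha^a_{b,j}$. This gives a right inverse up to an error $o(1)$, which a Neumann series removes. The same holds if $o(m)$ candidates at each vertex are forbidden.

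For each ordered edge $ab$ of $V$ and each $i<m$, reserve $2\lceil m^{2/3}\rceil$ rectangles $\{i,i+1\}\times\{j,j+\lfloor m^{1/2}\rfloor\}$ of candidates. Choose them greedily, so that they are disjoint and each vertex meets $O(m^{2/3})$ of them. We call them \emph{switches}. In half of the switches for each $(a,b,i)$ select one diagonal, and in the rest select the other. Select every other candidate independently with probability $p$, and call the resulting pattern $\epsilon^0$. With high probability, in each block the degrees are $pm+o(m)$ and $\epsilon^0-p$ has operator norm $o(m)$. In particular, the force is $o(m)$.

Let $\theta\to0$ slowly. Off the switches, replace $\epsilon^0$ by $\pi=(1-\theta)\epsilon^0+\theta p+\pi'$, where $\pi'=o(\theta)$ is chosen to make the force exactly zero. Then $\pi\in[0,1]$. Round these weights, applying the rounding theorem to the following affine functionals:
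\begin{itemize}
\item the force at each $y\in Y$;
\item $(\log m)^{-1}$ times the sum of the forces at $x_{a,i}$ over each dyadic interval of indices $i$, in a parallel frame;
\item the sum $\sum|\pi-\epsilon^0|$ over the candidates at each vertex.
\end{itemize}
The resulting graph differs from $\epsilon^0$ in $o(m)$ edges at each vertex. Its force is $O(1)$ on $Y$. Its forces $\mathbf b_i$ at the points $x_{a,i}$ have partial sums $O(\log^2m)$. Hence
$$\mathbf b_i=\mathbf v_i-\mathbf v_{i-1}+O(m^{-1}\log^2m),\qquad \mathbf v_i=O(\log^2m),\quad \mathbf v_0=\mathbf v_m=0.$$

Flipping a switch transfers a force $\pm\lambda m^{-1/2}(\mathbf f_{ab}+o(1))$ from $x_{a,i}$ to $x_{a,i+1}$, with side effects $O(\lambda/m)$ at its four vertices. Since $\lambda m^{1/6}\gg\log^2m$, we can transfer $\mathbf v_i$ up to an error $O(\lambda m^{-1/2})$. The side effects total $O(\lambda m^{-1/3})$ at each vertex. We obtain a graph $B$ whose force is $O(1)$ on $Y$ and $o(\lambda)$ on $X$.

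\emph{Step 3: the Hessian.} At positions within $O(1/m)$ of the present ones, the Hessian $\mathsf H$ of the length of $B$ satisfies
\begin{equation}\label{hess}
\begin{aligned}
m\dist(\xi|_X,\kk)&\leq C\big(\|(\mathsf H\xi)|_X\|+\|\xi\|\big),\\
m\dist(\xi,\kk)&\leq C\big(\|\mathsf H\xi\|+\|\xi\|\big).
\end{aligned}
\end{equation}
Indeed, $\mathsf H$ is $O(1)$ on $\kk$ because the force is $O(1)$. So we may assume $\xi|_X\perp\kk$. Let $\mathsf A_a>0$ and $\mathsf A_{ab}$ be the blocks of the Hessian in Lemma \ref{weighted}(b), and let $\bar\xi_b$ be the mean of $\xi$ over the points $x_{b,j}$. Then
$$m^{-1}(\mathsf H\xi)_{a,i}=\mathsf A_a\xi_{a,i}+\sum_b\mathsf A_{ab}\bar\xi_b+(\mathsf E\xi)_{a,i}+o(\|\xi|_X\|)+O(\|\xi\|/m).$$
The operator $\mathsf E$ comes from $\epsilon^0-p$. For the normalized $\ell^2$ norm on $X$ it satisfies $\|\mathsf E\xi\|_2=o(\|\xi\|_2)$ and $\|\mathsf E\xi\|\leq C\|\xi\|_2$. Averaging in $i$ controls $\bar\xi$. Positivity of $\mathsf A_a$ then controls $\|\xi\|_2$, and after that $\|\xi|_X\|$. The rows at $y\in Y$ have positive diagonal blocks $m(\mathsf A_y+o(1))$, which gives the second estimate. By symmetry of $\mathsf H$, projecting $\mathsf H\xi$ onto $\kk^\perp$ changes it only by $O(\|\xi\|)$.

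\emph{Step 4: balancing $X$.} Move $Y$ by $\exp K$, where $K\in\kk$ and $|K|\leq C_1/m$. By \eqref{hess} and the contraction principle, a displacement of $X$ orthogonal to $\kk$ makes the force on $X$ lie in $\kk$. Its size is $O(1/m)$. For a unit $K'\in\kk$,
$$\sum_y\langle\nabla_y\mL,K'\rangle=m\sum_y\langle\mathsf A_yK,K'\rangle+O(1).$$
The constants do not depend on $C_1$ once $m$ is large, and the form on the right is positive definite. For large $C_1$, Brouwer's theorem gives $K$ for which the left side vanishes for all $K'$. The force on $X$ is then also orthogonal to $\kk$, hence zero. Applying $\exp(-K)$ restores $Y$. The force on $Y$ remains $O(1)$.

\emph{Step 5: links.} Let $k<2A$. The total force at $y\in Y_k$ from all edges chosen so far is bounded, so we may assume that it converges. Cancel it exactly by finitely many new edges at $y$, called \emph{links}, with directions in $\Omega$ if $y\to x_*$. This is possible because every vector is a sum of elements of a symmetric open set of unit vectors. With enough links, the sum of their directions is a submersion even after any two are deleted. We may therefore put the limit links in general position, with far ends in $M_*$, and adjust them slightly for each $m$. Let $Y_{k+1}$ be the set of far ends.

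Take the links to have lengths comparable to a small $\ell$, independent of $m$. When $Y_{k+1}$ moves by $\exp(tK)$, the second derivative of their total length is at least $c\ell^{-1}\sum_{Y_k}|K|^2-C|K|^2$. It is thus positive definite on $\kk$, and $Y_{k+1}$ has the required properties.

\emph{Step 6: the exact net.} The force now vanishes except on $Y_{2A}$. Write the positions at level $k$ as $\phi_k(\exp\xi_k)$, where $\xi_k\perp\kk$, $\phi_0=\mathrm{id}$ and $\phi_k=\phi_{k-1}\exp K_k$. The variable $K_k$ affects only the links between levels $k-1$ and $k$. The derivative in $K_k$ vanishes at the origin, since all lower levels are balanced. By Step 5 we can eliminate $K_k$ with the implicit function theorem.

In the remaining variables, the blocks \eqref{hess} have inverses $O(1/m)$. The links contribute $O(1)$ to the Hessian, $e_0$ and $e_1$ contribute $O(m^{1/2})$, and all third derivatives are $O(m)$. So there is a critical point with $\|\xi_k\|=O(1/m)$, and
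$$\|\xi_k\|\leq Cm^{-1}(\|\xi_{k-1}\|+\|\xi_{k+1}\|)\qquad(k<2A,\ \xi_{-1}=0).$$
Hence $\|\xi_0\|=O(m^{-2A-1})$. This proves (N2) and (N3). The same elimination inverts the full Hessian modulo $\kk$ with norm $O(m)$, which is (N1).

\emph{Step 7: separation.} Each $X_k$ is balanced and lies within $O(1/m)$ of the grid of Step 2, where the force was $o(\lambda)$. By \eqref{hess}, its displacement is a Killing field of size $O(1/m)$ plus $o(\lambda/m)$. Thus $x_{a,i}-x_{a,i'}=\lambda m^{-1}(i-i')(t_a+o(1))$.

Suppose that $e,e'$ have distinct limits with a common end, and let $o,o'$ be their corresponding ends. Either $o=o'$, or the direction of $o'-o$ tends to $\pm t_a$, $\pm\partial_s$ or $\pm\partial_{\Re w}$. General position gives
$$d(x,x')\geq c\big(d(x,o)+d(o,o')+d(o',x')\big).$$
If one of the edges is $e_0$ or $e_1$, then (N4) follows from the definition of $\Omega$.

Finally, suppose that $e,e'$ have the same limit $ab$. Write them as graphs over it, and pass from $e$ to $e'$ by moving one end at a time. The normal displacement is
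$$\lambda m^{-1}\big((i-i')(s_1-s)J_0+(j-j')(s-s_0)J_1\big).$$
Here $s_1,s_0$ are the parameters of the ends held fixed, and $J_0,J_1$ are close to fixed multiples of the normal parts of $t_a,t_b$. They are independent by admissibility. For a limit edge $yb$ only the second term occurs. This proves (N4).
\end{proof}

\section{The reduced problem}\label{sec:red}

Put $\delta=e^{-m}$. We write $X\lesssim Y$ for $|X|\leq m^CY$ when $m$ is large. In this section the exponent $C$ does not depend on $A$.

\subsection{Dipole potentials}
For a complex function $z$ on an edge $e$ which vanishes at both ends, put
$$\|z\|=\sum_{j=0}^2\sup\sfs^{1/2}|(\delta\sfs\partial_s)^jz''|,\qquad
H_e[z](x)=4\pi\int_0^Lz(t)\,\partial_wG(x,\cdot)(t,0)\,dt .$$
The function $H_e[z]$ is harmonic off $e$ and has the pole $z/w$. Near an end it is modelled on
$$\Theta(s,w)=\frac{s+\sqrt{s^2+|w|^2}}{2w}=\frac sw+\frac{\bar w}{4s}+O(|w|^3/s^3)\qquad(s>0).$$
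This function is $0$-homogeneous and meromorphic on each sphere about the origin. Let
$$H^0=z'(0)\chi_0\Theta(s,w)-z'(L)\chi_1\Theta(L-s,w)+\chi\tilde z/w .$$
Here $\chi_0,\chi_1$ cut off at distance $L/3$ from the ends and are independent of $w$ near the axis. The function $\chi$ is a cutoff supported in $\{|w|<\sfs\}$ and equal to one on $\{|w|<\sfs/2\}$. Finally, $\tilde z=O(\sfs^{3/2})$ is chosen so that the total pole is $z/w$. The following lemma is proved in the appendix. It holds uniformly for metrics $C^{10}$-close to $g$.

\begin{lemma}\label{pot}
Let $\|z\|\leq1$ and $h=H_e[z]-H^0$. Let $R$ and $r$ be the distances to the ends of $e$ and to $e$. Then $h\lesssim1$ and $\nabla h\lesssim R^{-1/2}\log(2R/r)$. For $r<\sfs/4$ there are $b(s),\mathbf h(s)\lesssim\sfs^{-1/2}$ such that
$$\nabla_wh-\nabla_w\Big(-\tfrac12(P_ez)\,\bar w\log\frac r\sfs+b\,\frac{\bar w^2}w\Big)-\mathbf h\lesssim\sfs^{-1/2}\Big(\frac r{\delta\sfs}\Big)^{1/2}.$$
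\end{lemma}

Consequently the mean of $\partial_{\bar w}H_e[z]$ over $\{|w|=r\}$ is $-\frac12(P_ez)\log(r/\sfs)+f+o(1)$ as $r\to0$, where
\begin{equation}\label{self}
f-\frac{z'(0)}{4s}+\frac{z'(L)}{4(L-s)}\lesssim\sfs^{-1/2}\|z\|.
\end{equation}

For $e'\neq e$ with $\{e,e'\}\ne\{e_0,e_1\}$ we have
\begin{equation}\label{cross}
\partial_{\bar w}H_e[z]\big|_{e'}\lesssim D^{-1/2}\sfs^{-1/2}\|z\|,
\end{equation}
where $w$ and $\sfs$ refer to $e'$. If the edges have no common vertex, then $|\nabla^2G|\leq Cd^{-3}$ and (N4) give the bound $m^C\|z\|/(\sfs+D)$. Suppose that they share a vertex. In its tangent space, $\partial_{\bar w}$ annihilates $\Theta$ along $e'$, by our orientation convention. So $\Theta$ contributes a smooth function $\lesssim\|z\|$, and Lemma \ref{pot} bounds the rest. By interior estimates, \eqref{cross} also holds after applying $(\delta\sfs\partial_s)^j$, $j\leq2$.

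\subsection{The resonant pair}
Identify $e_1$ with $e_0$ by a linear change of parameter, and put $P=P_{e_0}$. In the coordinates of $e_0$, the edge $e_1$ is a graph $w=D\mathsf j(s)+O(m^CD^2)$. Here $\mathsf j=1+O(l^2)$ is the Jacobi field with boundary values $1$. The normal frame of $e_1$ is conjugate to that of $e_0$, up to $O(m^CD)$.

With $\mathsf d^2=D^2|\mathsf j(s)|^2+(s-t)^2$, the kernel of $z\mapsto\partial_{\bar w}H_{e_1}[z]|_{e_0}$ is therefore $-\frac34D^2\mathsf j(s)^2\mathsf d^{-5}+O(m^C\mathsf d^{-2})$. The extension of $z$ by zero is Lipschitz. Integrating in $t$, and arguing in the same way on $e_1$, we obtain
\begin{equation}\label{pair}
D^2\partial_{\bar w}H_{e_1}[z]\big|_{e_0}+z/\bar{\mathsf j}^2\lesssim D\|z\|,\qquad
D^2\partial_{\bar w}H_{e_0}[z]\big|_{e_1}+z/\mathsf j^2\lesssim D\|z\|.
\end{equation}

The operator
$$T(z_0,z_1)=\big(P^{-1}(z_1/\bar{\mathsf j}^2),\,P^{-1}(z_0/\mathsf j^2)\big)$$
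is self-adjoint for the form $-\sum_i\int\bar z_iPz_i$. After rescaling, it converges to the flat operator with $\mathsf j=1$. Hence its largest eigenvalue $\nu_*\sim l^2/\pi^2$ is simple, with a gap of order $l^2$. The eigenvector $\bz_*=(z_0^*,z_1^*)$ can be normalized so that $z_0^*$ and $-z_1^*$ are $(1+o(1))\sin(\pi s/l)$. Put $U=H_{e_0}[z_0^*]+H_{e_1}[z_1^*]$.

\begin{lemma}\label{driven}
For $e\neq e_0,e_1$ we have $\|\zeta_e[U]\|\lesssim D^{-1/2}$ and $|\zeta_e[U]|\geq\sfs/m$.
\end{lemma}
\begin{proof}
The upper bound is \eqref{cross}. Since $\partial_w-\partial_{\bar w}=-i\partial_{\Im w}$, the function $U/l$ converges to $-8iU_*$ away from $x_*$. This gives the lower bound for edges with a good limit.

Now let $e$ leave a vertex of $e_0\cup e_1$, with $s$ measured from that vertex. Let $\mathbf n$ be the unit normal to both $e$ and the axis of the pair. By the definition of $\Omega$ we have $|\mathbf n\cdot\mathbf d|\geq\frac13$. In flat space, for $x\in e$ and $y$ on the axis,
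$$\partial^x_{\mathbf n}\partial^y_{\mathbf d}|x-y|^{-1}=(\mathbf n\cdot\mathbf d)|x-y|^{-3}.$$
The true kernel differs from this one by a relative error $O(L_0+D/s)+o(1)$. So, for $s\geq C_0D$ with $C_0$ large, a fixed real component of $\partial_{\bar w}U$ is at least
$$c\int_0^l\frac{\sin(\pi t/l)}{(s+t)^3}\,dt\geq\frac{c\,l}{s(s+l)^2}.$$
For $s\leq C_0D$ we have $|\partial_{\bar w}U|\leq C/(lD)+m^Cs^{-1/2}$, by the two arguments used for \eqref{cross}. This interval contributes at most $Cl^{-1}\min(s,D)(L-s)$ to $\zeta_e[U](s)$. The interval $[C_0D,l]$ contributes at least $c\log(l/D)$ times as much, with a definite sign. The middle third of $e$ contributes at least $cl\sfs$ with the same sign.
\end{proof}

\subsection{The approximate solution}
Our parameters are a complex function $\beta_e$ on each edge, a complex function $F$ and a real function $\varphi$ on $M$, and a displacement $\xi\perp\kk$ of the vertices. They satisfy
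\begin{equation}\label{par}
|\beta_e|\leq\eta_e\sfs^{-1/2},\qquad \|F\|_{W^{20,2}},\ \|\varphi\|_{W^{20,2}}\leq\delta^{1/2},\qquad\|\xi\|\leq\delta .
\end{equation}
Here $\eta_e=D^{9/10}$ on $e_0,e_1$, and $\eta_e=D^{1/4}$ on the other edges. With the weak-$*$ topology, the parameters form a compact, convex, metrizable set.

Let $S$ be mollification at scale $\delta$ in the variable $\log(s/(L-s))$. Define $\bz=(z_{e_0},z_{e_1})$ and \emph{real} numbers $\nu,\mu$ by
\begin{equation}\label{defz}
(\nu-T)\bz=P^{-1}S\beta+i\mu\bz_*,\qquad\bz-\bz_*\perp\bz_* .
\end{equation}
The component along $\bz_*$ determines $\nu$ and $\mu$. The spectral gap then determines $\bz$, and $|\nu-\nu_*|+|\mu|+\|\bz-\bz_*\|\lesssim D^{9/10}$. Put
$$\Lambda=2\nu/D^2,\qquad\rho=e^{-\Lambda},\qquad\tilde g=e^{2\rho\varphi}g .$$
Note that $\rho$ is smaller than every fixed power of $\delta$.

Move the vertices by $\xi$ and join them by $\tilde g$-geodesics. From now on $\Gamma$, its Fermi coordinates, $H_e$, $P_e$ and $U$ refer to this graph and to $\tilde g$. The operators $P,T$ and the vector $\bz_*$ are kept fixed, and edges are identified with the old ones by linear changes of parameter. The preceding estimates are unaffected. For $e\neq e_0,e_1$ set
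\begin{equation}\label{defze}
z_e=2\Lambda^{-1}\big(P_e^{-1}S\beta_e-\zeta_e[U]\big).
\end{equation}
By Lemma \ref{driven}, for large $A$,
\begin{equation}\label{size}
\|z_e\|\lesssim D^{3/2},\qquad D^2\sfs\lesssim|z_e|\qquad(e\ne e_0,e_1).
\end{equation}
Finally, let $H=\sum_eH_e[z_e]+H_F$. Here $H_F$ has mean zero and solves $\Delta_{\tilde g}H_F=e^{-2\rho\varphi}(F-c_F)$, with $c_F$ the constant required for solvability. Off $\Gamma$ we have
\begin{equation}\label{Heq}
\Delta_gH=F-c_F-\rho\nabla\varphi\cdot\nabla H .
\end{equation}

Let $\kappa=\nabla H\cdot\nabla H/H^2$, where the product is the complex bilinear one given by $\tilde g$. Near an interior point of $e$, Lemma \ref{pot} gives
$$\kappa=(z'/z)^2+\tilde g^{-1}(dw,dw)/w^2-4z^{-1}\partial_{\bar w}H+O(r\log r).$$
Thus $\kappa=\kappa^\circ+o(1)$ as $r\to0$, where $\kappa^\circ=\kappa_0(s,\arg w)+\kappa_1(s)\log r$ is even in $w$. Define $\mR_e$ to be $z$ times the mean of $\kappa^\circ$ over the circle $\log r=\log(\rho|z|)+\frac12$. Explicitly,
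\begin{equation}\label{res}
\begin{aligned}
\mR_e&=n_e-4\,\partial_{\bar w}(H-H_e[z_e])-2\Lambda P_ez_e,\\
n_e&=z'^2/z-4f+k_1z+(P_ez)\big(1+2\log|z/\sfs|\big),
\end{aligned}
\end{equation}
where $k_1$ is a bounded curvature term. Put $\alpha_e=4D^{-2}$ on the pair. On the other edges put $\alpha_e=4$ and $Pz_e^*=0$. Define $\hat\beta$ by
\begin{equation}\label{hat}
\mR_e=\alpha_e\big(\hat\beta_e-S\beta_e-i\mu Pz_e^*\big).
\end{equation}

\begin{proposition}\label{red}
If $A$ is large enough, then $|\hat\beta_e|\leq\eta_e\sfs^{-1/2}$ on every edge.
\end{proposition}
\begin{proof}
By \eqref{self}, the terms of order $1/\sfs$ in $z'^2/z$ and $4f$ cancel. So $n_e\lesssim c_0^{-1}\|z\|^2\sfs^{-1/2}$ whenever $|z|\geq c_0\sfs$ with $c_0\geq D^3$. This gives $n_e\lesssim\sfs^{-1/2}$ on the pair. By \eqref{size}, it gives $n_e\lesssim D\sfs^{-1/2}$ on the other edges.

On the pair, \eqref{cross}, \eqref{pair} and \eqref{res} show that $\frac14D^2\mR-P(T-\nu)\bz\lesssim D\sfs^{-1/2}$. By \eqref{defz}, this difference is $\hat\beta$. On another edge, \eqref{defze} gives
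$$\hat\beta_e=\tfrac14n_e-\partial_{\bar w}(H-H_e[z_e]-U).$$
By \eqref{cross} and \eqref{size}, this is $\lesssim\big(D+D^{-1/2}(D^{9/10}+D^{3/2})+\delta^{1/2}\big)\sfs^{-1/2}$. The exponents hidden in $\lesssim$ do not depend on $A$, so the claim follows.
\end{proof}

\section{Existence of the harmonic maps}\label{sec:glue}

We now fix $A$. From here on $\lesssim$ may also hide powers of $1/D$ and $\Lambda$.

\subsection{Function spaces}
Give the Riemann sphere the round metric
$$\frac{|dH|^2}{(1+\rho^2|H|^2)^2}=a(q)|dq|^2,\qquad q=1/H,\quad a(q)=(\rho^2+|q|^2)^{-2}.$$
It is homothetic to $\mathbb S^2$. Let $u_0$ be the map given by $H$.

There is $\epsilon=m^{-C}$ such that the tubes $\{|w|<\epsilon\sfs\}$ are disjoint, and in each of them $|wH-z|\leq|z|/2$ and $\nabla(wH)\lesssim1$. Represent a section $v$ along $u_0$ by $\dot H$ off $\Gamma$ and by $\dot q=-q^2\dot H$ in the tubes. Let $\chi$ be a cutoff supported in the tubes and equal to one on the half tubes. Define
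$$u(v)=H+\frac{\dot H}{1-\chi\dot H/H}.$$
On the half tubes this is simply $1/u(v)=q+\dot q$. For the energy of the original metric $g$, put
$$\mF(v)[\psi]=-\tfrac d{dt}\big|_{t=0}E(u(v+t\psi)),\qquad\mF(v)=\mF(0)-Jv+\mathcal N(v),$$
where $J$ is the Hessian of $E\circ u$ at $v=0$.

Let $R$ be the distance to the vertex set. Cover the complement of the vertices, with bounded overlap, by \emph{cells} $Q$ of diameter comparable to $\epsilon R$, depending continuously on the parameters. The cells are cylinders about the edges lying in the half tubes, and balls avoiding the quarter tubes. Let $R_Q$ be the size of $R$ on $Q$. We always rescale a cell to unit size, which divides the energy by $R_Q$ up to a power of $m$.

In a cylinder we identify $v$ with $\dot q$ and set
$$\sigma=\rho+|w|,\qquad|dv|_\circ=|v_s|+|v_{\bar w}|+\sigma|dv| .$$
There we have $q\lesssim\sigma\lesssim\rho+|q|$, $dq\lesssim1$ and $|dq|_\circ\lesssim\sigma$. In a ball we identify $v$ with $\dot H$ and set $\sigma=1$, $|dv|_\circ=|dv|$. Define
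$$\|v\|_Q^2=\int_Q\sigma^{-4}(|v|^2+|dv|_\circ^2),\qquad\|v\|_\gamma^2=\sum_QR_Q^{-2\gamma}\|v\|_Q^2 .$$
We replace $|dv|_\circ^2$ by a sum of squares, so that these are Hilbert norms. Let $\mathcal X$ and $\mathcal Y$ be the completions of the sections vanishing near the vertices, for $\gamma=\frac14$ and $\gamma=-\frac54$ respectively. Then
$$\sum_Q R_Q\|v\|_Q\|\psi\|_Q\leq\|v\|_{\mathcal X}\|\psi\|_{\mathcal Y},\qquad\sum_Q R_Q^{3/2}\|\psi\|_Q\lesssim\|\psi\|_{\mathcal Y}.$$
So it will suffice to estimate one cell at a time, using a partition of unity.

We also need pointwise norms. For a section $v$ and a functional $\psi\mapsto\int\langle f,\psi\rangle$, put
$$[v]=\sup_{Q,B} R_Q^{-1/4}\sigma^{-1}\|v\|_{W^{2,4}(B)},\qquad[f]=\sup_{Q,B} R_Q^{-1/4}\sigma\|f\|_{L^4(B)} .$$
Here $B$ runs over the balls of radius $\sigma/10$ in $Q$, and the norms are computed after dilating $B$ to unit size. Set $\tn v=\|v\|_{\mathcal X}+[v]$ and $\tn f=\|f\|_{\mathcal Y^*}+[f]$.

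Along an edge, let $\psi_0(s)$ and $\psi_1(s)$ be the means of $\psi$ and $\psi/w$ over the annulus $\rho\sfs<|w|<2\rho\sfs$, taken before rescaling. Write $\psi=\psi_0+\psi_1w+\psi^\perp$. In the next lemma the norm on the right is taken on a slightly larger cylinder.

\begin{lemma}\label{dec}
In a cylinder,
$\rho^{-1}\|\psi_0\|_{W^{1,2}}+\|\psi_1\|_{W^{1,2}}+\|\sigma^{-3}\psi^\perp\|_{L^2}\lesssim\|\psi\|_Q$.
In particular $\psi-\psi^\perp\lesssim\sigma\|\psi\|_Q$.
\end{lemma}
\begin{proof}
The first two bounds follow from the Cauchy--Schwarz inequality on the annulus. For the third, cut $\psi$ off and apply the Cauchy--Pompeiu formula on each slice. For $|w'|>\rho$, subtract from the kernel $(w-w')^{-1}$ its first-order Taylor polynomial in $w$. This changes $\psi$ by an affine function of $w$. The new kernel is at most $C\sigma(w)^2\sigma(w')^{-2}|w-w'|^{-1}$.

On the unit disc, convolution with $|w|^{-1}$ maps $L^2$ to $L^\Lambda$ with norm $O(\Lambda)$. Also $\|\sigma^{-1}\|_{L^{2\Lambda/(\Lambda-2)}}\lesssim1$. Hence the modified function $\tilde\psi$ satisfies $\|\sigma^{-3}\tilde\psi\|_{L^2}\lesssim\|\psi\|_Q$. The same then holds for $\tilde\psi^\perp=\psi^\perp$.
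\end{proof}

\begin{lemma}\label{loc}
The form $J$ is $\lesssim1$ on $\mathcal X\times\mathcal Y$. For $\psi$ supported in a cell,
\begin{equation}\label{gard}
J(\psi,\psi)\geq m^{-C}\|\psi\|_Q^2-m^C\|\sigma^{-2}\psi\|_{L^2}^2 .
\end{equation}
If $\tn v,\tn{v'}\leq\delta^{1/2}$, then $\tn{\mathcal N(v)-\mathcal N(v')}\lesssim(\tn v+\tn{v'})\tn{v-v'}$.
\end{lemma}
\begin{proof}
In a ball all coefficients are smooth functions of $(v,dv)$ with polynomial bounds, and the claims are standard. In a cylinder let $\vartheta(s)=e^{-\rho\varphi(s,0)}$. The wedge product of $\vartheta\,ds$ with the pulled-back area form is a null Lagrangian. Subtracting it, as in \cite{BCL}, leaves the density $\frac12a(q)\mathcal Q(dq)$, where
\begin{equation}\label{Q}
\mathcal Q(dq)=\vartheta\big(|q_s|^2+4|q_{\bar w}|^2\big)+O(\sigma^2)|dq|^2 .
\end{equation}
The bilinear form $\mathcal Q$ is bounded in the norm $|\cdot|_\circ$. Moreover $a^{(j)}\lesssim\sigma^{-4-j}$ and $|dq|_\circ\lesssim\sigma$. So the integrand of $J(v,\psi)$ is $a\mathcal Q(dv,d\psi)$ plus terms
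$$\lesssim\sigma^{-4}\big(|v||d\psi|_\circ+|dv|_\circ|\psi|+|v||\psi|\big).$$
This proves boundedness.

Applying $\|\nabla_wf\|_{L^2}=2\|f_{\bar w}\|_{L^2}$ to $f=\psi/\sigma$ gives
$$\int\sigma^{-2}|d\psi|^2\leq C\int\sigma^{-2}(|\psi_s|^2+|\psi_{\bar w}|^2)+C\int\sigma^{-4}|\psi|^2 .$$
If $\psi$ is supported where $\sigma\leq m^{-C}$, the error in \eqref{Q} is therefore absorbed, and \eqref{gard} follows. Where $\sigma\geq m^{-C}/2$, we use the ordinary G{\aa}rding inequality. A partition of unity combines the two.

For the last claim, consider the third derivative of the density at $q+v_0$ in the directions $v_1,v_2,\psi$. Assume $\tn{v_0}\leq\delta^{1/2}$ and $\tn{v_1},\tn{v_2}\leq1$. Put $\mathsf h=\sum_i(|v_i|+|dv_i|_\circ)$. Then $\mathsf h\lesssim1$, $v_i\lesssim\sigma$ and $|d(q+v_0)|_\circ\lesssim\sigma+\mathsf h$. The third derivative is therefore
$$\lesssim\sigma^{-4}\mathsf h|d\psi|_\circ+\sigma^{-5}\mathsf h^2|\psi| .$$
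Split $\psi$ as in Lemma \ref{dec}. The integral is then $\lesssim\|\sigma^{-2}\mathsf h\|_{L^2}\|\psi\|_Q$, which gives the estimate in $\mathcal Y^*$. Finally, dilate a ball $B$ to unit size and divide $q$ by $\sigma$. The harmonic map operator then has polynomially bounded coefficients. Since $W^{2,4}\subset C^1$, the estimate for $[\,\cdot\,]$ follows.
\end{proof}

\subsection{The error}
Near a vertex, choose coordinates which agree with the Fermi coordinates in each tube and with normal coordinates up to $O(m^CR^2)$. By Lemma \ref{pot}, $H$ is asymptotic to
$$\omega=\text{const}+\sum_ez_e'\,\Theta_e,$$
where $z'_e\ne0$ is the outgoing slope on $e$ and $\Theta_e$ is the corresponding rotated copy of $\Theta$. By the orientation convention, $\omega$ is the cone over a rational map. In particular it is a harmonic map, and $\nabla\omega\cdot\nabla\omega=0$ in the flat metric. In rescaled cells, $H-\omega$ (in balls) and $w(H-\omega)$ (in cylinders) are $\lesssim R_Q^{1/2}$ in $C^1$.

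Substitute $H=\omega+(H-\omega)$ in $\nabla H\cdot\nabla H$. Every remaining term contains a factor $H-\omega$ or a deviation of the metric from the flat one. By Lemma \ref{pot}, we obtain $\nabla H\cdot\nabla H\lesssim R_Q^{1/2}$ in balls. In cylinders, with $r=|w|$, we obtain
\begin{equation}\label{kap}
\kappa\lesssim R_Q^{1/2}\log(2/r),\qquad\kappa-\kappa^\circ\lesssim R_Q^{1/2}(r/\delta)^{1/2}.
\end{equation}

Define the functionals
\begin{align*}
Z(F,\varphi)[\psi]&=\int_M\langle F\partial_H-\rho\,du_0(\nabla\varphi),\psi\rangle,\\
\mathcal M(\mR)[\psi]&=\pi\sum_e\Re\int_e\bar z_e^2\,\mR_e\,\bar\psi_1\,ds .
\end{align*}
In the first, $F$ and $\varphi$ are arbitrary and $u_0$ is fixed. Since $\rho\|\sigma^{-2}\|_{L^2}\lesssim1$, we have $\tn{Z(F,\varphi)}\lesssim\|F\|_{C^0}+\|\varphi\|_{C^1}$.

\begin{lemma}\label{err}
The functional
$$\mathcal E=\mF(0)-Z(F-c_F,\varphi)-\mathcal M\big(\alpha_e(\hat\beta_e-\beta_e-i\mu Pz_e^*)\big)$$
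satisfies $\tn{\mathcal E}\lesssim\delta$.
\end{lemma}
\begin{proof}
By \eqref{Heq}, the tension of $u_0$ is the integrand of $Z(F-c_F,\varphi)$ plus a term $\tau'$. Up to the factor $e^{2\rho\varphi}$, this term is
$$-\frac{2\rho^2\bar H\,\nabla H\cdot\nabla H}{1+\rho^2|H|^2}\,\partial_H=\frac{2\rho^2q\,\kappa}{\rho^2+|q|^2}\,\partial_q .$$
The formula holds across the edges, since $q$ is Lipschitz and a line has zero capacity. In balls, $\tau'\lesssim\rho^2R_Q^{1/2}$. By \eqref{kap} and the definition of $\psi_1$, both $\tau'$ and the $\mathcal M$ term have $[\,\cdot\,]\lesssim\rho^2$.

In a cylinder we pair $\tau'$ with the three parts of $\psi$, omitting the factor $R_Q^{1/2}$. The part $\psi^\perp$ contributes $\lesssim\rho^2\|\sigma^{-2}\log(2/r)\|_{L^2}\|\psi\|_Q\lesssim\rho\|\psi\|_Q$. In the other two parts, replace $q$ by $w/z$, $\kappa$ by $\kappa^\circ$, and the volume form by the flat one. By \eqref{kap} and Lemma \ref{dec}, the error is $\lesssim(\rho/\delta)^{1/2}\|\psi\|_Q$. The part $\psi_0$ then contributes nothing, because $\kappa^\circ$ is even.

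For the part $\psi_1w$, substitute $r=\rho|z|t$ and use
$$\int_0^\infty\frac{t^3\,dt}{(1+t^2)^3}=\frac14,\qquad\int_0^\infty\frac{t^3\log t\,dt}{(1+t^2)^3}=\frac18 .$$
The result is $\mathcal M(\mR)[\psi]$, up to a negligible tail. By \eqref{hat}, it remains to bound $\mathcal M(\alpha_e(\beta_e-S\beta_e))$. We have $\beta-S\beta=\sfs\,\partial_sY$ with $|Y|\leq C\delta\sfs^{-1/2}$. Integrate by parts and use the $W^{1,2}$ bound for $\psi_1$.
\end{proof}

\subsection{The linearized equation}
\begin{proposition}\label{lin}
The operator $(v,F',\varphi')\mapsto Jv-Z(F',\varphi')$ from $\mathcal X\times W^{20,2}\times W^{20,2}$ to $\mathcal Y^*$ is onto. For the datum $f$, the solution of least norm satisfies
$$\tn v+\|F'\|_{W^{20,2}}+\|\varphi'\|_{W^{20,2}}\lesssim\tn f .$$
\end{proposition}
\begin{proof}
For $\psi\in\mathcal Y$, let $\Upsilon$ be the norm of the adjoint operator applied to $\psi$. We first show that $\|\psi\|_{\mathcal Y}\lesssim\Upsilon$.

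\emph{Step 1: the cone.} The Jacobi form of $\omega$ on $\mathbb R^3$ is
$$J_0(v,v)=\int|\partial_Rv|^2+R^{-2}\langle\mathcal Av,v\rangle,$$
where $\mathcal A=2\bar\partial^*\bar\partial$ is the Jacobi operator of the holomorphic map $\omega|_{\mathbb S^2}$. The nonzero spectrum of $\mathcal A$ is that of $2\bar\partial\bar\partial^*$. By the Bochner--Kodaira formula it lies in $[2,\infty)$, because the pulled-back tangent bundle has nonnegative curvature.

Hardy's inequality and Lemma \ref{loc}, applied to $\omega$, show that $J_0(v,v)$ is polynomially equivalent to $\|v\|_{-1/2}^2$. With $t=\log R$ and $\hat v=R^{-\gamma}v$, it follows that $\|v\|^2_\gamma$ is polynomially equivalent to
$$\int_{\mathbb R\times\mathbb S^2}|\partial_t\hat v|^2+\langle\mathcal A\hat v,\hat v\rangle+|\hat v|^2.$$
After Fourier transform in $t$, the form $J_0$ on $\mathcal X\times\mathcal Y$ has symbol $\mathcal A+k^2-\frac5{16}-\frac32ik$. Its modulus is at least $c(1+k^2+\mathcal A)$. Hence $\|\psi\|_{\mathcal Y}\lesssim\|J_0\psi\|_{\mathcal X^*}$ on the cone.

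\emph{Step 2: localization.} Near a vertex, identify sections along $u_0$ and $\omega$ through $\dot q$ in cylinders and $\dot H$ in balls, interpolating on the overlaps. The coefficients in the proof of Lemma \ref{loc} then show that $J-J_0\lesssim R_Q^{1/2}$ on each cell. So the estimate of Step 1 holds for $J$ when $\psi$ is supported in $\{R<h\}$, with $h=m^{-C}$ small. Apply it to a cutoff of $\psi$. The commutator terms are supported where $R$ is comparable to $h$. There, and for larger $R$, we apply \eqref{gard}. This yields
\begin{equation}\label{semi}
\|\psi\|_{\mathcal Y}\lesssim\Upsilon+\sum_{R_Q\geq h/10}\|\sigma^{-2}\psi\|_{L^2(Q)} .
\end{equation}

\emph{Step 3: the lower order term.} Let $\eta$ be a negative power of $m$. Compare $\psi_1$ with the mean of $\psi/w$ over $\eta<r<2\eta$. By Lemma \ref{dec}, in a cylinder we obtain
\begin{equation}\label{low}
\|\sigma^{-2}\psi\|_{L^2}\lesssim\rho^{-1}\|\psi_0\|_{L^2}+\eta^{-2}\|\psi\|_{L^2(r>\eta)}+\eta\|\psi\|_Q .
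\end{equation}
Fix $\eta$ so that the last terms are absorbed in \eqref{semi}.

Testing with $Z(F',0)$ bounds the $W^{-20,2}$ norm of $\psi$ on $\{r>\eta/2\}$, and on the balls, by $m^C(\Upsilon+\rho\|\psi\|_{\mathcal Y})$. Next take $\varphi'$ equal to $\Re(\bar\gamma(s)w)$ near the axis, with $\gamma$ supported in the cell. To keep $\varphi'$ smooth we use the Fermi coordinates of $g$, which differ from those of $\tilde g$ by $O(m^C\rho)$ in $C^1$. On a slice, $\int a(q)$ is $\pi|z|^2\rho^{-2}$ to leading order. Lemma \ref{dec} gives
$$Z(0,\varphi')[\psi]=-\pi\Re\int\gamma\,\overline{z\psi_0}\,\rho^{-1}\,ds+O\big(\rho^{1/2}\|\gamma\|_{C^1}\|\psi\|_{\mathcal Y}\big).$$
So the $W^{-20,2}$ norm of $z\psi_0/\rho$ is $\lesssim\Upsilon+\rho^{1/2}\|\psi\|_{\mathcal Y}$.

Both $z\psi_0/\rho$ and $\psi|_{r>\eta/2}$ are $\lesssim\|\psi\|_{\mathcal Y}$ in $W^{1,2}$. By interpolation, the remaining terms of \eqref{semi} and \eqref{low} are at most $m^{-C'}\|\psi\|_{\mathcal Y}+m^{C''}\Upsilon$, with $C'$ as large as we wish. Thus $\|\psi\|_{\mathcal Y}\lesssim\Upsilon$.

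Duality gives surjectivity and the bounds in the Hilbert norms. By Lemma \ref{dec}, the quadratic mean of $v$ on a ball $B$ of radius $\sigma/10$ is $\lesssim\sigma\|v\|_Q$. The interior $W^{2,4}$ estimate on $B$ then bounds $[v]$.
\end{proof}

By Lemmas \ref{loc} and \ref{err}, we can now solve $Jv-Z(F',\varphi')=\mathcal E+\mathcal N(v)$ by contraction in the ball $\tn v\leq\delta^{1/2}$. The solution satisfies $\tn v+\|F'\|_{W^{20,2}}+\|\varphi'\|_{W^{20,2}}\lesssim\delta$ and
\begin{equation}\label{sol}
\mF(v)=Z(F-F'-c_F,\varphi-\varphi')+\mathcal M\big(\alpha_e(\hat\beta_e-\beta_e-i\mu Pz_e^*)\big).
\end{equation}

The functions $\hat\beta,F',\varphi'$ depend continuously on the parameters, in the weak-$*$ topology. Indeed, if the parameters converge, then the $z_e$ converge in $C^4_{\rm loc}$ because of $S$, and the metrics converge in $C^{10}$. Hence $\hat\beta$ converges pointwise. The coefficients of the equation and of the norms also converge away from the vertices, with uniform bounds. Having least norm means being the image under the adjoint of an element of $\mathcal Y$, and these elements are bounded by Proposition \ref{lin}. This condition and the equation pass to weak limits. Uniqueness in the contraction argument identifies the limit.

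\subsection{Proof of Theorem \ref{main}}
At a vertex $x$, let
$$\mathbf b_x=\frac1{8\pi}\int_{\mathbb S^2}\theta\,|d\omega_x|^2\,d\theta,$$
where the target is now scaled to the unit sphere. Up to an error $O(m^C\rho)$, the energy of $\omega_x$ lies in discs of radius $\rho^{1/2}$ about its poles, and each disc carries energy $4\pi$. So $\mathbf b_x$ is the sum of the outgoing edge directions, up to $O(m^C\rho^{1/2})$. Transport $\mathbf b$ to the original vertices. By (N1) we have $\mathbf b=-\Hess\mL\,\xi+O(m^C\delta^2)$. Let $\Pi$ be the projection onto $\kk^\perp$, and put $\xi'=\xi+(\Hess\mL)^{-1}\Pi\mathbf b$. Then $\xi'\lesssim\delta^2$.

By Proposition \ref{red}, the continuous map
$$(\beta,F,\varphi,\xi)\mapsto(\hat\beta,F',\varphi',\xi')$$
preserves the set \eqref{par}. The Schauder--Tychonoff theorem provides a fixed point. Let $u=u(v)$ be the corresponding map. Then $\Pi\mathbf b=0$, and \eqref{sol} becomes
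\begin{equation}\label{last}
\mF(v)=-Z(c_F,0)-4\mu D^{-2}\mathcal M(iP\bz_*).
\end{equation}
Since $[v]<\infty$, the rescalings of $u$ at a vertex $x$ converge to $\omega_x$ in $C^1_{\rm loc}(\mathbb R^3\setminus\{0\})$. In particular $|du|=O(1/R)$, and $u\in W^{1,2}$.

\emph{Harmonicity.} The left side of \eqref{last} vanishes on any variation $\psi$ induced by a Killing field of the target. The cutoff at the vertices causes no error, because $|du|=O(1/R)$.

First take the field $(b+\rho^2\bar bH^2)\partial_H=-(bq^2+\rho^2\bar b)\partial_q$ with $b=c_F$. Then $Z(c_F,0)[\psi]=(1+o(1))|c_F|^2\operatorname{Vol}(M)$, while $\psi_1\lesssim\rho|c_F|/\sfs$. Hence $c_F\lesssim\rho|\mu|$.

Next take $iH\partial_H=-iq\partial_q$. Then $\psi_1=-iz^{-1}(1+O(m^C\delta))$. Since $\bz-\bz_*\perp\bz_*$, we get
$$\mathcal M(iP\bz_*)[\psi]=-\pi\sum_i\int\bar z_i^*Pz_i^*+O(m^C\delta)\geq1.$$
Hence $\mu\lesssim|c_F|$. The two inequalities force $c_F=\mu=0$.

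So $u$ is a $W^{2,4}_{\rm loc}$ harmonic map away from the vertices, and is therefore smooth there. Points have zero capacity, so $u$ is weakly harmonic on $M$.

\emph{Stationarity.} The tensor $T_u=\frac12|du|^2g-du^*du$ is divergence-free off the vertices. Integrate by parts outside small balls and use the convergence to $\omega_x$. For every vector field $X$ this gives
$$\int_M\langle T_u,\nabla X\rangle=-4\pi\sum_x\langle\mathbf b_x,X(x)\rangle .$$
The left side vanishes for $X\in\kk$. Since $\Pi\mathbf b=0$, the transported $\mathbf b$ is the restriction of a Killing field $K$. Taking $X=K$ gives $\sum_x|K(x)|^2\lesssim\delta|K|^2$. By the choice of $Y_0$, this forces $K=0$. Thus $\mathbf b=0$ and $u$ is stationary.

\emph{Index and energy.} Hardy's inequality and $|d\omega|=O(1/R)$ give
$$J_0(v,v)\geq c\int|\nabla v|^2+R^{-2}|v|^2$$
for some $c>0$. The same inequality, with $c/2$, holds for the second variation of $u$ in a small ball about each vertex. Elsewhere $|du|$ is bounded. A partition of unity gives $E''(u)(v,v)\geq c'\|v\|_{W^{1,2}}^2-C\|v\|_{L^2}^2$, so the index is finite.

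Finally, the image of each normal disc in a tube covers at least half of $\mathbb S^2$. Hence $E(u)\geq\pi\mL(\Gamma)\geq m$. Letting $m\to\infty$ completes the proof. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{weighted}}
Let $V_j\subset\mathcal B$ be increasing finite sets with dense union.

\emph{Claim.} Let $\zeta_j$ be uniformly bounded fields on $V_j$ with $d\ell_{ab}(\zeta_j)\leq o(1)$, locally uniformly over admissible pairs. Then a subsequence converges uniformly to a Killing field.

Let $Z$ be a Hausdorff limit of the graphs of $\zeta_j$, and let $\zeta$ be a Borel selection from $Z$. Parametrize admissible pairs by the initial vertex, the direction $\bu$, the length and the two markings, and take the product measure. By Liouville's theorem this measure is invariant under exchange of the ends. For fixed $a$, its marginal is even in $\bu$. So $d\ell_{ab}(\zeta)\leq0$ has integral zero, and vanishes almost everywhere.

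Near any $a$, fix three typical partners $b$ in independent directions. They show that $\zeta$ agrees almost everywhere with a smooth field $\tilde\zeta$ which does not depend on the marking. Letting $\ell_{ab}\to0$ shows that $\tilde\zeta$ does not depend on the orientation, and is Killing. If $(a,\zeta_0)\in Z$, then $\langle\zeta_0-\tilde\zeta(a),\bu\rangle\geq0$ for almost all $\bu$ in a symmetric open set. So $\zeta_0=\tilde\zeta(a)$, which proves the claim.

Apply the claim to fields normalized by $\|\zeta_j\|=\dist(\zeta_j,\kk)=1$. It shows that, for large $j$, a field on $V_j$ with all $d\ell_{ab}\leq0$ is Killing. This gives (a). Call a system of real weights with zero force a \emph{stress}. By Stiemke's theorem of the alternative, there is a positive stress.

It now suffices to find any stress whose Hessian has kernel $\kk$. Indeed, this is a Zariski open condition on stresses, and the positive ones form a nonempty open cone. Suppose that there is no such stress for infinitely many $j$. Take a stress of maximal Hessian rank, and $\xi_j$ in its kernel with $\|\xi_j\|=\dist(\xi_j,\kk)=1$. By maximality of the rank, the Hessian of every stress vanishes on $(\xi_j,\xi_j)$. By duality there is a field $\eta_j$ such that
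\begin{equation}\label{ruled}
\Hess\ell_{ab}(\xi_j,\xi_j)+d\ell_{ab}(\eta_j)=0\quad\text{on all edges.}
\end{equation}
By the claim, $\eta_j$ may be taken bounded. Pass to a Hausdorff limit $(\xi,\eta)$ of the graphs. It may be multivalued, and all of its values satisfy \eqref{ruled}.

Take four consecutive points on a short geodesic, with alternating orientations and markings, so that the pairs $12,23,34,14$ are admissible. The function $\ell_{12}+\ell_{23}+\ell_{34}-\ell_{14}$ has a minimum there. By \eqref{ruled}, its Hessian vanishes on $\xi$. Hence the normal parts of $\xi$ at the four points lie on one Jacobi field. Varying the geodesic through the second point shows that $\xi$ is single-valued, hence continuous, and independent of the marking. Letting the second point tend to the first shows that it is independent of the orientation.

So $\xi$ is a vector field on $M$ whose normal part along each short geodesic is a Jacobi field. Averaging this relation over the geodesics through a point expresses $\xi$ as a smoothing operator applied to itself. Thus $\xi$ is smooth. Using three fixed partners in \eqref{ruled} as before, $\eta$ is also a smooth vector field on $M$.

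Divide \eqref{ruled} by $\ell_{ab}$ and let $\ell_{ab}\to0$. We find that $\langle\nabla_\bu\xi,\bu\rangle^2$ agrees with a quadratic form on unit vectors. So the irreducible polynomial $|\bu|^2$ divides $\langle\nabla_\bu\xi,\bu\rangle$, and $\xi$ is conformal, with some factor $\phi$. A conformal field changes the curvature of a geodesic by $-(\nabla\phi)^\perp$. The Jacobi property therefore makes $\phi$ constant, and $\phi=0$ because $M$ is closed. Hence $\xi\in\kk$, contradicting the normalization. This proves (b), after scaling the weights.

Finally, (a) says that $d\ell$ has the largest possible rank. This rank is locally constant, so the space of stresses varies continuously. Both properties therefore persist under perturbation. \qed

\subsection{Proof of Lemma \ref{pot}}
In Fermi coordinates, $\Delta$ differs from the flat Laplacian by $O(|w|^2)\nabla^2+O(|w|)\nabla$. Since $\Theta$ is harmonic in the flat metric and $\tilde z=O(\sfs^{3/2})$, we have $\Delta H^0\lesssim R^{-1/2}/r$ off $e$.

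Apply Green's formula outside a shrinking tube about $e$. It shows that the distributions $\Delta H^0$ and $\Delta H_e[z]$ have the same singular part. So $h$ is a bounded constant plus the Green potential of a function $\lesssim R^{-1/2}/r$. Integrate this bound against $|\nabla G|\leq Cd^{-2}$ over dyadic regions in $R$. This gives the estimates for $h$ and $\nabla h$.

Near the axis, the expansion $g_{ss}=1-\mathrm{Rm}(w,\partial_s,\partial_s,w)+O(r^3)$ gives
$$\Delta H^0=\frac{P_ez}w+k_2z\,\frac{\bar w}{w^2}+O(m^C\sfs^{-1/2}),$$
where $k_2$ comes from the trace-free part of this curvature term. The curvature of the normal plane does not contribute at order $1/r$. In the plane,
$$\Delta(\bar w\log r)=2/w,\qquad\Delta(\bar w^2/w)=-8\bar w/w^2 .$$
On a ball of radius $\delta\sfs$ centred on the axis, subtract
$$-\tfrac12(P_ez)\,\bar w\log(r/\delta\sfs)+\tfrac18k_2z\,\bar w^2/w$$
from $h$. By the definition of $\|z\|$, the remainder has Laplacian $\lesssim\sfs^{-1/2}(\delta\sfs)^{-1}$. Its oscillation is $\lesssim\delta\sfs^{1/2}$, because $\log(1/\delta)=m$. The interior $C^{1,1/2}$ estimate gives the stated expansion for $r<\delta\sfs/2$. For larger $r$, the expansion follows from the bound on $\nabla h$. \qed

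\end{document}
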